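\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage,hyperref}
\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathscr L}
\newcommand{\DD}{\mathcal D}
\newcommand{\m}{\mathbf m}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\coker}{coker}
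\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\tp}{top}

\title{Quadratic twists of elliptic curves and the odd part of the Tate--Shafarevich group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E/\Q$ be an elliptic curve with $\Gal(\Q(E[2])/\Q)\cong S_3$. The rank zero half of Goldfeld's conjecture says that, among twists of root number $+1$, the analytic order of $\Sha(E^{(d)})$ rarely takes the value $0$. We prove that it takes \emph{every} value rarely, namely for $O(X/\log^{1/75}X)$ discriminants $|d|<X$. We also prove that its odd part is equidistributed among the odd squares modulo each power of $2$, independently of $\Sha(E^{(d)})[2^\infty]$. In particular, the odd part of $\Sha$ tends to infinity along almost all rank zero twists. The proof rests on a Pfaffian formula which controls the central value as a $2$-adic number, beyond its valuation.
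\end{abstract}

\maketitle

\section{Introduction}

\subsection{Goldfeld's conjecture and the order of $\Sha$}
Let $E/\Q$ be an elliptic curve of conductor $N$, and let $N_r(E,X)$ count the fundamental discriminants $|d|<X$ for which the twist $E^{(d)}$ has analytic rank $r$. Ono--Skinner \cite{OS} proved $N_0(E,X)\gg X/\log X$. For curves with $\Gal(\Q(E[2])/\Q)\cong S_3$, Kriz--Li \cite{KL} proved
$$N_r(E,X)\gg X/\log^{5/6}X\qquad(r=0,1),$$
under a hypothesis $(\bigstar)$ on the $2$-adic logarithm of a Heegner point. Smith \cite{Sm1,Sm2} then showed that almost all twists of any $E$ have $2^\infty$-Selmer corank at most one. A recent preprint of OpenAI \cite{OA1} proves the $2$-converse theorem and deduces Goldfeld's conjecture: analytic ranks $0$ and $1$ each have density $1/2$.

We go beyond nonvanishing in rank zero. Let $\DD^+(X)$ be the set of fundamental discriminants $|d|<X$ such that $E^{(d)}$ has root number $+1$; asymptotically it contains half of them. Put
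$$S(d)=\frac{L(E^{(d)},1)\,|E^{(d)}(\Q)_{\rm tor}|^2}{\Omega(E^{(d)})\prod_pc_p(E^{(d)})}\in\Q,$$
where $\Omega$ is the N\'eron volume of the real points. By \cite{OA2}, the Birch and Swinnerton-Dyer formula holds for all elliptic curves over $\Q$ of analytic rank zero. So $S(d)$ is either $0$ or the perfect square $|\Sha(E^{(d)})|$. The model of \cite{CKRS} suggests that no value is taken often.

\begin{conjecture}\label{conj}
For each $m$, one has $\#\{d\in\DD^+(X):S(d)=m\}\ll X^{3/4+\varepsilon}$.
\end{conjecture}

Goldfeld's conjecture for $r=0$ is the bound $o(X)$ for $m=0$. The results above do not give this bound for $m=1$. They see only the $2$-adic valuation of $S(d)$, which vanishes for a positive proportion of $d$. Our main result treats all values. For $S(d)\neq0$, write $S(d)^{\rm odd}=2^{-\operatorname{ord}_2S(d)}S(d)$.

\begin{theorem}\label{thm:main}
Let $E/\Q$ be any elliptic curve with $\Gal(\Q(E[2])/\Q)\cong S_3$, and put $\delta=1/75$.
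\begin{enumerate}
\item For every $m\in\Q$,
$$\#\{d\in\DD^+(X):S(d)=m\}\ll\frac X{\log^\delta X}.$$
\item Let $\mathcal G$ be any set of isomorphism classes of finite abelian $2$-groups. Let $\DD_{\mathcal G}(X)$ consist of the $d\in\DD^+(X)$ with $S(d)\ne0$ and $\Sha(E^{(d)})[2^\infty]\in\mathcal G$. For all $c\ge3$ and $a\equiv1\pmod 8$,
$$\#\{d\in\DD_{\mathcal G}(X):S(d)^{\rm odd}\equiv a\bmod 2^c\}=\frac{\#\DD_{\mathcal G}(X)}{2^{c-3}}+O\Big(\frac X{\log^\delta X}\Big).$$
\end{enumerate}
The implied constants depend only on $E$.
\end{theorem}

This gives the following sharper form of the count $N_0(E,X)$.

\begin{corollary}\label{cor:main}
For such $E$ and any $H\geq1$, the number of fundamental discriminants $|d|<X$ for which $E^{(d)}$ has analytic rank zero and the odd part of $\Sha(E^{(d)})$ has order greater than $H$ is
$$\#\DD^+(X)+O\big(H^{1/2}X/\log^{1/75}X\big).$$
\end{corollary}

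\begin{remark}
Radziwi\l\l--Soundararajan proved an upper bound of the conjectured size for $S(d)$ for almost all $d$ \cite{RS1}. Under GRH they proved a lower bound for a quarter of the $d$ \cite{RS2}. We know of no earlier unconditional proof that $S(d)^{\rm odd}\to\infty$ on a set of density one. Even for Selmer corank $\ge2$, the bound in \cite[Remark 1.3]{Sm1} saves only $\exp(-c\sqrt{\log\log\log X})$.
\end{remark}

\begin{remark}
We do not reach Conjecture \ref{conj}. Our method obtains at most one binary digit of $S(d)$ from each prime factor of $d$, so it cannot save a power of $X$. We do not treat twists of rank one, or curves with smaller mod $2$ image.
\end{remark}

\subsection{A Pfaffian formula for central values}
The key identity (Theorem \ref{thm:pf}) has the shape
$$S(d)=\pm V(d)\det B(d)=\pm V(d)\operatorname{Pf}(B(d))^2 .$$
Here $B(d)$ is an alternating matrix over $\Z_2$ which presents the Selmer group, and $V(d)\in\Z_2^\times$. We cannot compute $V(d)$. However, as the prime factors of $d$ vary, $V(d)$ satisfies stronger congruences than the entries of $B(d)$ do. So it cannot cancel their oscillation.

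\begin{remark}
Several ideas are borrowed. Grids of twists, and the appearance of a bilinear symbol after summing over a cube, come from Smith \cite{Sm1}. The comparison of Kato's element with a determinant over the group ring of a family of twists, up to a bounded power of $2$, comes from \cite{OA1} and Burungale--Tian \cite{BT}. We need exact integrality, with no hypothesis on $\mu$-invariants (compare \cite[Theorem C]{BT}). We obtain it from auxiliary primes in the style of Kolyvagin and Taylor--Wiles; see also \cite{KN}. Passing from one twist to all twists follows Greenberg--Vatsal \cite{GV}. The quadratic form in \S\ref{sec:alt} is a version of that of Zarhin and Poonen--Rains \cite{PR}. The changes of local conditions in \S\ref{sec:sel} follow Mazur--Rubin \cite{MR}.
\end{remark}

\subsection{A by-product: the $2$-part of the BSD formula}\label{sec:by}
For each sign that occurs among the $d$ of root number $+1$, fix a discriminant $d_*$ of that sign with $L(E^{(d_*)},1)\neq0$ \cite{FH}. From \cite{OA2} we take
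\begin{equation}\label{eq:base}
\operatorname{ord}_2S(d_*)=\operatorname{ord}_2|\Sha(E^{(d_*)})|.
\end{equation}
For a given $E$ this is a finite computation on at most two curves. The only other use of \cite{OA2} is to interpret $S(d)$ as the square $|\Sha(E^{(d)})|$, in Theorem \ref{thm:main}(2) and Corollary \ref{cor:main}. All other inputs are published. Along the way we deduce from \eqref{eq:base} the following case of \cite{OA1,OA2}.

\begin{corollary}\label{cor:bsd}
Let $E$ be as in Theorem \ref{thm:main} and let $dd_*>0$. Then $S(d)\ne0$ if and only if $\Sel_{2^\infty}(E^{(d)})$ is finite. In that case $S(d)/|\Sel_{2^\infty}(E^{(d)})|$ is a $2$-adic unit.
\end{corollary}

\subsection{Structure of the paper}
In \S\ref{sec:kato} we identify Kato's element with a vector of minors, up to a unit. The Pfaffian formula is proved in \S\ref{sec:pf}. In \S\ref{sec:grids} we show that it applies to almost all twists. Theorem \ref{thm:main} is proved in \S\ref{sec:proof}, and \S\ref{sec:ex} gives examples.

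\section{Kato's element as a vector of minors}\label{sec:kato}

\subsection{The strategy of the proof}
Kato's element $z$ lies in the kernel of a $g\times(g+1)$ matrix $D$ over a group ring $R$. So $z=U\m$, where $\m$ is the vector of maximal minors of $D$. Kato's divisibility controls the poles of $U$ away from $2$. At $2$, we deform $D$ until it is a generic matrix, whose kernel is spanned by its minors. Once we know $U\in R$, equation \eqref{eq:base} shows that $U$ is a unit.

\subsection{Notation}
Let $T=T_2E$, with Galois action $\rho$ and Weil pairing $\langle\,,\rangle$, and let $M=E[2]$. The module $M$ is absolutely irreducible, and $H^1(S_3,M)=0$. Write $\chi_d$ for the character of $\Q(\sqrt d)$, and $G_\Sigma$ for the Galois group of the maximal extension of $\Q$ unramified outside $\Sigma$.

Fix decomposition groups $G_v$. For odd $p$, fix in $G_p$ a Frobenius lift $\varphi_p$ and a lift $\tau_p$ of a generator of tame inertia. A prime $p\nmid 2N$ is \emph{silent} if $\varphi_p$ has order $3$ on $M$. It is a \emph{transposition prime} if this order is $2$.

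Fix a finite set $\Sigma_0$ containing $\infty$ and the primes dividing $2Nd_*$, such that the primes above it generate the class group of $\Q(M)$. Restricting to $\Q(M)$, we see that
\begin{equation}\label{eq:sha}
\text{a class in $H^1(\Q,M)$ which is trivial at $\Sigma_0$ and unramified elsewhere is zero.}
\end{equation}
Hence $\dim H^1(G_\Sigma,M)\le6|\Sigma|$ for $\Sigma\supset\Sigma_0$. We use local and global duality and Euler characteristics as in \cite[Chapter I]{Mi}.

\subsection{A presentation of Galois cohomology}\label{sec:pres}
Let $\Sigma\supset\Sigma_0$ be finite. Let $R$ be a complete noetherian local ring, flat over $\Z_2$, with residue field $\F_2$. Let $\chi:G_\Sigma\to R^\times$ be a continuous character sending complex conjugation $\iota$ to $\pm1$. Put $\T=T\otimes R(\chi)$.

The cochains of $G_\Sigma$ and of $G_v$ with values in $\T$ are represented by \emph{minimal} complexes $C$ and $C_v$. These consist of finite free $R$-modules, and their differentials vanish modulo the maximal ideal (see \cite[\S\S3.4, 4.2]{Ne}). Tensoring with a finitely generated $R$-module $\mathcal A$ computes the cohomology of $\T\otimes\mathcal A$. We represent restriction by chain maps $C\to C_v$.

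For $p\notin\Sigma_0$, the relation $\varphi_p\tau_p=\tau_p^p\varphi_p$ shows that $C_p$ is the minimal model of $\T\to\T^2\to\T$, with second differential
\begin{equation}\label{eq:tame}
(u(\tau_p),u(\varphi_p))\longmapsto(\varphi_p-\nu_p)u(\tau_p)+(1-\tau_p^p)u(\varphi_p),\qquad\nu_p=1+\tau_p+\dots+\tau_p^{p-1}.
\end{equation}
Put $\epsilon_p=\det(\varphi_p-\nu_p\mid\T)$. If $\chi$ is unramified at $p$, then $\epsilon_p/p^2$ is the Euler factor at $p$. If $p$ is silent, then $\epsilon_p\in R^\times$ and $C_p=0$.

We have $C^0=0$. By \eqref{eq:sha} and global duality, $H^2(G_\Sigma,M)\cong\bigoplus_{v\in\Sigma}H^2(G_v,M)$. Therefore
\begin{equation}\label{eq:C2}
C^2\cong\bigoplus_{v\in\Sigma}C_v^2 .
\end{equation}
Thus an element of $C^1$ is a cocycle as soon as all its restrictions are.

If the discriminant $\Delta_E$ is negative, then $C^i_\infty=0$ for $i>0$. If $\Delta_E>0$, then $C_\infty^1=\T$, with differential $1+\iota$, which is twice a projector of rank one. Define
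$$D:C^1\longrightarrow R^g$$
by taking the local differentials at the finite places of $\Sigma$, together with this projector when $\Delta_E>0$. It is the minimal model of the fibre of $C\to\tau_{\ge2}C_\infty$. So it is unique up to change of bases, and compatible with base change.

The Euler characteristic formula shows that $C^1$ has rank $g+1$. Let $\m\in\ker D=H^1(G_\Sigma,\T)$ be the vector of signed maximal minors, so that $\eta(\m)=\det(D,\eta)$ for every linear form $\eta$. If we add to $\Sigma$ a prime $\ell$, the localization sequence makes the new matrix block triangular. Its diagonal blocks are $D$ and the minimal model of $\varphi_\ell-\ell$. So $\m$ is multiplied by $\epsilon_\ell$, up to a unit.

Suppose $R=\Z_2$ and $\chi=\chi_d$. Let $Z_v\subset C_v^1$ consist of the cocycles whose class lies in the Kummer image of $E^{(d)}(\Q_v)$. It is a direct summand, and for $v\neq2$ it contains all cocycles. By \eqref{eq:C2},
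\begin{equation}\label{eq:sel}
\Sel_{2^\infty}(E^{(d)})=\ker\Big(C^1\otimes\Q_2/\Z_2\longrightarrow\bigoplus_{v\in\Sigma}(C^1_v/Z_v)\otimes\Q_2/\Z_2\Big).
\end{equation}

\subsection{Kato's theorem}
Let $\Lambda=\Z_2[[t]]$ be the Iwasawa algebra of the cyclotomic $\Z_2$-extension, with tautological character $\kappa$. Let $F/\Q$ be a finite real abelian $2$-extension, unramified outside $\Sigma$, with group $\Delta_F$ and tautological character $\theta$. Take
$$R=\Lambda[\Delta_F],\qquad\chi=\chi_{d_*}\theta\kappa,\qquad\OO=\Lambda_{(2)}[\Delta_F].$$
If $\sqrt{dd_*}\in F$, write $r\mapsto r(d)$ for the specialization $R\to\Z_2$ with $t\mapsto0$ and $\chi\mapsto\chi_d$.

\begin{theorem}[Kato]\label{thm:kato}
The module $H^1(G_\Sigma,\T)[1/2]$ is free of rank one over $R[1/2]$, and $H^2(G_\Sigma,\T)$ is torsion. There is a class $z\in H^1(G_\Sigma,\T)[1/2]$ with the following properties.
\begin{enumerate}
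\item[(a)] $\exp^*z(d)=\pm L_\Sigma(E^{(d)},1)\,\omega_d/\Omega(E^{(d)})$, where $\omega_d$ is a N\'eron differential and $L_\Sigma$ omits the Euler factors in $\Sigma$.
\item[(b)] It is compatible with shrinking $F$, and adding $\ell$ to $\Sigma$ multiplies it by $\epsilon_\ell/\ell^2$.
\item[(c)] At each maximal ideal of $R[1/2]$,
$$\len H^2(G_\Sigma,\T)\le\len\big(H^1(G_\Sigma,\T)/z\big)+\len H^2(G_2,\T).$$
The last term vanishes if $E$ has potentially good reduction at $2$.
\item[(d)] $z\in H^1(G_\Sigma,\T)\otimes_R\OO$.
\end{enumerate}
\end{theorem}

\begin{proof}
Everything except (d) is \cite[Theorems 12.4 and 12.5]{Ka}, applied to the twists of the newform $f$ of $E^{(d_*)}$ by the characters of $\Delta_F$. We have multiplied Kato's class by the Euler factors at the odd primes of $\Sigma$, which adds equal lengths to the two sides of (c). Kato's class $z_\gamma$ depends linearly on $\gamma\in H^1(E^{(d_*)}(\mathbb C),\Q)$, and is determined by its dual exponentials at characters of finite order. Choose $\gamma$ integral, with value $1$ on a generator of the $\iota$-invariant cycles. Then $z_\gamma$ satisfies (a) with the least real period in place of $\Omega$. So we take $z=z_\gamma$ if $\Delta_E<0$, and $z=z_\gamma/2$ if $\Delta_E>0$.

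We check the power of $2$ in (d). Since $M$ is irreducible, Kato's lattice $V_{\Z_2}(f)$ is homothetic to the lattice of $E^{(d_*)}$. By linearity in $\gamma$ we may identify them. This lattice is generated by Manin symbols \cite[Theorem 13.6]{Ka}. To each symbol, \cite[(8.1.3)]{Ka} attaches integral classes over cyclotomic fields, depending on auxiliary integers $c,c'>1$. By \cite[Theorems 6.6 and 9.7]{Ka}, the linear combination corresponding to $\gamma$ maps to $(c^2-c\sigma_c)(c'^2-c'\sigma_{c'})z_\gamma$. The two factors are units in $\OO$, so $z_\gamma$ satisfies (d).

If $\Delta_E>0$, the period lattice is rectangular, so we may choose $\gamma$ to vanish on the anti-invariant cycles. Push the same integral class forward along the two characters $\theta\kappa$ and $\theta\kappa\chi_{-4}$. The images agree in $H^1(G_\Sigma,\T/2)$. The second is zero, since its dual exponentials vanish and $H^1$ is torsion-free. So the first is divisible by $2$.
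\end{proof}

Define $U$ in the total ring of fractions of $R$ by $z=U\m$. By (b), it is compatible up to units with changes of $F$ and $\Sigma$.

\begin{theorem}\label{thm:unit}
We have $U\in R^\times$.
\end{theorem}

\subsection{Integrality at the prime $2$}

\begin{lemma}\label{lem:mu}
We have $U\in\OO$.
\end{lemma}

\begin{proof}
The ring $\OO$ is local, with maximal ideal $\mathfrak m$ and residue field $\Bbbk=\F_2((t))$. Put $\bar\Lambda=\F_2[[t]]$ and $W^\pm=M\otimes\bar\Lambda(\kappa^{\pm1})$. Let $\bar D$ be the image of $D$ over $\bar\Lambda$, and let $r$ be the rank of its cokernel. If $r=0$, then $\m$ generates $\ker D$ over $\OO$ and we are done. So let $r\geq1$.

The kernel of $\bar D$ consists of the classes in $H^1(G_\Sigma,W^+)$ satisfying the Kummer condition at $\infty$. Let $x_0,\dots,x_r$ be a basis. The dual Selmer group consists of the classes in $H^1(G_\Sigma,W^-)$ which satisfy the Kummer condition at $\infty$ and vanish at the finite places of $\Sigma$. In the Greenberg--Wiles formula for the difference of the two ranks, the place $2$ contributes $2$, the real place $-1$, and the others $0$. So the dual group has a basis $y_1,\dots,y_r$.

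\emph{Step 1.} Let $H$ be the absolute Galois group of $\Q(M,\mu_{2^\infty})$. We claim that the matrices
$$\Pi(h)=\big(\langle x_i(h),y_j(h)\rangle\big)_{i,j}\qquad(h\in H)$$
span $\Bbbk^{(r+1)\times r}$. Choose $\sigma\in G_\Q$ which is trivial on $M$ and has $\kappa(\sigma)\neq1$. It is central modulo $H$, and acts on $W^\pm$ by the scalar $\kappa(\sigma)^{\pm1}$. So restriction to $H$ is injective on $H^1(G_\Sigma,W^\pm)\otimes\Bbbk$. By absolute irreducibility, the vectors $(x_i(h))_i$ span $(W^+\otimes\Bbbk)^{r+1}$, and likewise for the $y_j$.

Suppose that $\Phi(h,h')=\sum c_{ij}\langle x_i(h),y_j(h')\rangle$ vanishes on the diagonal. It is biadditive, so $\Phi(h,h')=\Phi(h',h)$. Conjugating $h$ by $\sigma$ multiplies the two sides by the distinct scalars $\kappa(\sigma)^{\pm1}$. Hence $\Phi=0$, and all $c_{ij}$ vanish. This proves the claim. Fix elements $h_\alpha$ such that the $\Pi(h_\alpha)$ form a basis.

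\emph{Step 2.} Let $n$ be large. By Chebotarev's theorem, choose distinct primes $\ell_\alpha\equiv1\pmod{2^{n+2}}$ outside $\Sigma$ which split in $\Q(M)$. We require that all $x_i,y_j$ take the same values modulo $t^n$ at a Frobenius element $\varphi_\alpha$ of $\ell_\alpha$ as at $h_\alpha$. Then $\pi_\alpha=\kappa(\varphi_\alpha)-1\in\bar\Lambda$ is nonzero and divisible by $t^n$.

Adjoin to $F$ the cyclic fields of degree $2^n$ and conductor $\ell_\alpha$. This replaces $R$ by
$$R'=R[s_\alpha]/\big((1+s_\alpha)^{2^n}-1\big),\qquad1+s_\alpha=\chi(\tau_{\ell_\alpha}).$$
By \eqref{eq:sha}, we may use the values $u(\tau_{\ell_\alpha})$ as the last coordinates on the new $C^1$. The new matrix is $\left(\begin{smallmatrix}D_1&G\\D_2&D_3\end{smallmatrix}\right)$. Modulo the $s_\alpha$ we have $D_1=D$ and $D_3=\operatorname{diag}(\varphi_\alpha-\ell_\alpha)$. By \eqref{eq:tame}, $D_2u=(-s_\alpha u(\varphi_\alpha))_\alpha$.

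Over $R'\otimes_R\OO$ the block $D_3$ is invertible, so we may pass to $D'=D_1-GD_3^{-1}D_2$. The coefficient of $s_\alpha$ in $D'$ induces a map
$$\beta_\alpha:\ker\bar D\otimes\Bbbk\longrightarrow\coker\bar D\otimes\Bbbk .$$
Here $\pi_\alpha\beta_\alpha(x_i)$ is represented by a vector in $\bar\Lambda^g$ congruent to $G_\alpha x_i(h_\alpha)$ modulo $t^n$.

We claim that the $\beta_\alpha$ are linearly independent. Otherwise $\sum c_\alpha\pi_\alpha\beta_\alpha=0$, with $c_\alpha\in\bar\Lambda$ not all divisible by $t$. Let $t^e$ kill the torsion of $\coker\bar D$. Fix $i$, and put $w_\alpha=t^ec_\alpha x_i(h_\alpha)$. Then $Gw$ lies in the image of $\bar D$ modulo $t^n$. So some global class with coefficients in $W^+/t^n$ satisfies the Kummer condition at $\infty$ and has residue $w_\alpha$ at each $\ell_\alpha$. Pairing it with the $y_j$ and applying global reciprocity, we obtain
$$t^e\sum_\alpha c_\alpha\Pi(h_\alpha)\equiv0\pmod{t^n}.$$
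This is impossible for large $n$, since $e$ and the basis $\Pi(h_\alpha)$ do not depend on $n$.

\emph{Step 3.} Split off from $D'$ an invertible block of size $g-r$. There remains an $r\times(r+1)$ matrix with entries in the maximal ideal. Lift it to a matrix $\mathbf X$ over $\hat\OO[[s_\alpha]]$, whose maximal ideal we call $\mathfrak n$. By Step 2 the Jacobian of $\mathbf X$ is invertible, so this ring is $\hat\OO[[\mathbf X]]$. Since $(1+s_\alpha)^{2^n}-1\in\mathfrak n^n$, a lift $z'$ of the new zeta element satisfies $\mathbf Xz'\equiv0\pmod{\mathfrak n^n}$.

Over any commutative ring, the kernel of the generic $r\times(r+1)$ matrix is generated by its vector of minors (the Hilbert--Burch theorem). Apply this over $\OO/\mathfrak m^{n-1-j}$ to the part of $z'$ of degree $j$ in $\mathbf X$. We find that $z'$ is a multiple of the vector of minors modulo $\mathfrak n^{n-1}$. Now set $s_\alpha=0$. The Euler factors at the $\ell_\alpha$ are units in $\OO$, so $z\in\OO\m+\mathfrak m^{n-1}(C^1\otimes\OO)$. Letting $n\to\infty$, Krull's intersection theorem gives $z\in\OO\m$.
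\end{proof}

\subsection{Proof of Theorem \ref{thm:unit} and Corollary \ref{cor:bsd}}\label{sec:val}
The ring $R[1/2]$ is a product of principal ideal domains. Over it, $\m$ is a generator of $H^1$ times a generator of the characteristic ideal of $H^2$. If $E$ has potentially good reduction at $2$, then Theorem \ref{thm:kato}(c) and Lemma \ref{lem:mu} give $U\in R[1/2]\cap\OO=R$.

Otherwise $E/\Q_2$ is a quadratic twist of a Tate curve. Let $\mathrm{cyc}$ be the cyclotomic character. Then $H^2(G_2,\T)[1/2]=\T(-1)_{G_2}[1/2]$ is cyclic, and is killed by $g_\sigma=\chi(\sigma)^2-\mathrm{cyc}(\sigma)^2$ for all $\sigma\in G_2$. The same argument gives $g_\sigma U\in R$. Take $\sigma$ with $\mathrm{cyc}(\sigma)=5$, and a Frobenius lift $\sigma'$ with $\mathrm{cyc}(\sigma')=1$. The module $R/g_\sigma$ is finite free over $\Z_2[\Delta_F]$, and the class of $g_\sigma U$ in it is killed by $\theta(\sigma')^2-1$. So this class is a multiple of the norm element of $\langle\theta(\sigma')^2\rangle$.

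Apply this to larger fields $F$ in which $\sigma'$ has arbitrarily large order. Such fields arise from primes $\ell\equiv1\pmod{2^n}$ modulo which $2$ is not a fourth power. Projecting back to $F$, we see that the class of $g_\sigma U$ is divisible by every power of $2$. So it vanishes, and again $U\in R$.

It remains to compute a valuation. Write $\sim$ for equality up to $\Z_2^\times$, and specialize at $d$. Let $P$ generate $E^{(d)}(\Q_2)$ modulo torsion over $\Z_2$. Extend the Tate pairing with $P$ to a linear form $\eta$ on $C^1_2$. It maps the cocycles onto $\Z_2$, with kernel $Z_2$. At each finite $v$, the corresponding rows of $(D,\eta)$ are injective on $C^1_v/Z_v$, with cokernel of order $|H^2(G_v,\T)|=|E^{(d)}(\Q_v)[2^\infty]|=:h_v$. By \eqref{eq:sel},
$$\eta(\m(d))\sim|\Sel_{2^\infty}(E^{(d)})|\prod_vh_v,$$
where the order of an infinite group is read as $0$. On the other hand,
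\begin{equation}\label{eq:eta}
\eta(z(d))=\pm\log_{\omega_d}(P)\,L_\Sigma(E^{(d)},1)/\Omega(E^{(d)}).
\end{equation}
The N\'eron volume of $E^{(d)}(\Q_v)$ is $c_v/L_v(E^{(d)},1)$. It is $\sim h_v$ for odd $v$, and $\sim h_2/\log_{\omega_d}(P)$ for $v=2$. Hence $S(d)\sim U(d)\,|\Sel_{2^\infty}(E^{(d)})|$.

By \eqref{eq:base}, $U(d_*)$ is a unit. Since $R$ is local, $U$ is a unit. This proves both statements.\qed

\section{The Pfaffian formula}\label{sec:pf}

\subsection{Statement}

\begin{definition}
A \emph{slice} is a set of fundamental discriminants $d=d_1\prod_{i\in I\sqcup J}p_i$, with $d_1$ fixed and $p_i\in X_i$. The $X_i$ are disjoint finite sets of primes $>7$, outside $\Sigma_2=\Sigma_0\cup\{p\mid d_1\}$, and $J\ne\emptyset$. We require the following.
\begin{enumerate}
\item For $i\in I$, the primes of $X_i$ are silent. For $i\in J$, they are transposition primes whose Frobenius elements fix the same nonzero vector $m_i\in M$.
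\item Two primes of the same $X_i$ have the same square class at every $v\in\Sigma_2$.
\item No nonzero class in $H^1(G_{\Sigma_2},M)$ satisfies the Kummer condition of $E^{(d)}$ at all $v\in\Sigma_2$. By (2), this does not depend on $d$.
\end{enumerate}
We also fix signs $\varsigma_i$, and call $d$ \emph{matched} if $\chi_d(\varphi_{p_i})=\varsigma_i$ for all $i$.
\end{definition}

An \emph{$h$-cube} is a choice of two distinct primes $p_i,p_i'\in X_i$ for each of $h$ indices $i\in I$. Let $K_\Gamma$ be generated by the $\sqrt{p_ip_i'}$, with Galois group $\Gamma=\{\pm1\}^h$. The vertices of the cube correspond to the characters of $\Gamma$. So $\Z_2[\Gamma]$ is a ring of functions on the vertices. The alternating sum of $r\in\Z_2[\Gamma]$ over the vertices is $2^h\tp(r)$, where $\tp(r)$ is the coefficient of $(-1,\dots,-1)$.

Call a function on the slice \emph{tame} if the following holds. Choose any cube and any $a\ne b$ in $J$, and fix the primes with the remaining indices. Then for each $(p_a,p_b)$ the function restricts to an element of $\Z_2[\Gamma]$, and modulo $4\Z_2[\Gamma]$ this element has the form
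$$r_0+2r_1(p_a)+2r_2(p_b),\qquad r_0,\ r_1(p_a),\ r_2(p_b)\in\Z_2[\Gamma].$$
Tame functions form a ring. The inverse of a unit-valued tame function is tame. Every function of a single $p_i$ with values in $\Z_2^\times$ is tame.

\begin{theorem}\label{thm:pf}
On any slice there are a tame function $V$ with values in $\Z_2^\times$, and a $J\times J$ matrix $B(d)$ over $\Z_2$, with the following properties.
\begin{enumerate}
\item For matched $d$, the matrix $B(d)$ is alternating, its kernel on $(\Q_2/\Z_2)^J$ is isomorphic to $\Sel_{2^\infty}(E^{(d)})$, and
$$S(d)=\pm V(d)\det B(d).$$
\item On a cube, the entries of $B$ lie in $\Z_2[\Gamma]$. For $i\neq j$, the image of $B_{ij}$ in $\F_2[\Gamma]$ depends only on the cube, $p_i$ and $p_j$.
\item Let $a\ne b$, and let $p\in X_b$ split in $K_\Gamma$. There is a cocycle $\xi_p$ with values in $M\otimes\F_2[\Gamma]$, unramified outside $\Sigma_2$, $p$ and the primes of the cube, with $\xi_p(\tau_p)=m_b\otimes1$. For every $q\in X_a$ which splits in $K_\Gamma$, at $(p_a,p_b)=(q,p)$ we have
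$$B_{ab}=\langle m_a,\xi_p(\varphi_q)\rangle\quad\text{in }\F_2[\Gamma].$$
\end{enumerate}
\end{theorem}

\subsection{The Selmer matrix}
Put $\Sigma=\Sigma_2\cup\bigcup_iX_i$ and $\mathcal P=\bigcup_{i\in J}X_i$. Fix $d^0$ in the slice. Let $\Delta$ be the Galois group of the field generated by all $\sqrt{pp'}$ with $p,p'$ in a common $X_i$. From now on $R=\Z_2[\Delta]$, and $\chi$ is $\chi_{d^0}$ times the tautological character. So $\chi^2=1$.

Each $d$ in the slice gives a specialization $r\mapsto r(d)$ taking $\chi$ to $\chi_d$. The functions $r(d)$ are tame, because for $r\in\Delta$ they are products of signs depending on one prime each. Theorem \ref{thm:unit} and base change give $z=U\m$ with $U\in R^\times$.

For $p\in\mathcal P$, choose a basis $e_1,e_2$ of $T$ whose first vector is fixed by $\varphi_p$ modulo $2$. Cancel the two unit entries in the local complex. This leaves coordinates $(x_p,y_p)$ on $C_p^1$, given by $u(\tau_p)=x_p\operatorname{adj}(\varphi_p-\nu_p)e_2$ and $u(\varphi_p)=y_pe_2$. The differential \eqref{eq:tame} becomes
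$$\mathbb A_p=\epsilon_px_p+(1-\chi(\tau_p))y_p.$$
At $v\in\Sigma_2$, the representation $\T$ is defined over $\Z_2$. We take $C_v$ and $Z_v$ by extension of scalars.

The map $C^1\to\bigoplus_{v\in\Sigma_2}C^1_v/Z_v\oplus R^{\mathcal P}$, with last components $x_p$, is an isomorphism. Indeed, modulo the maximal ideal its kernel is the group in condition (3), and its cokernel is dual to the same group. On the summand $R^{\mathcal P}$, write $y_q=\sum_p\mathbb L_{qp}x_p$. By \eqref{eq:C2}, every solution $x\in\mathcal A^{\mathcal P}$ of the equations $\mathbb A_p=0$ defines a class in $H^1(G_\Sigma,\T\otimes\mathcal A)$.

Define
$$A(d)_{ij}=\mathbb L_{p_ip_j}(d)+\delta_{ij}\,\frac{p_i+1-\varsigma_ia_{p_i}(E)}2\qquad(i,j\in J).$$
Let $d$ be matched. For $p\nmid d$, we have $\mathbb A_p(d)=\epsilon_p(d)x_p$ with $\epsilon_p(d)\ne0$. After setting these $x_p$ equal to zero, the other equations have matrix $2A(d)$. By \eqref{eq:sel}, the Selmer group is the kernel of $A(d)$ on $(\Q_2/\Z_2)^J$.

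\begin{lemma}\label{lem:det}
There is a tame unit-valued function $V'$ with $S(d)=\pm V'(d)\det A(d)$ for matched $d$.
\end{lemma}

\begin{proof}
Let $c_1,c_2$ denote nonzero constants depending on the slice. Take the form $\eta$ of \S\ref{sec:val} for $d^0$. The rows of $(D,\eta)$ at $v\in\Sigma_2$ factor through $C_v^1/Z_v$ by constant matrices. So for some $U'\in R^\times$,
$$\eta(z(d))=c_1U'(d)\det A(d)\prod_{p\in\mathcal P,\ p\nmid d}\epsilon_p(d).$$
The curves $E^{(d)}$ and $E^{(d^0)}$ are isomorphic over $\Q_2$, and their N\'eron differentials differ by $\pm\sqrt{d^0/d}\in\Z_2^\times$. The Tamagawa product and the Euler factors at $\Sigma_2$ are constant on the slice, and the rational torsion is trivial. So \eqref{eq:eta} reads
$$\eta(z(d))=\pm c_2\sqrt{d^0/d}\;S(d)\prod_{p\in\Sigma\setminus\Sigma_2,\ p\nmid d}\epsilon_p(d)/p^2 .$$

The factors $\epsilon_p(d)$ with $p\in\mathcal P$ cancel. The product over the silent $p\nmid d$ is the value of a unit of $R$, divided by $\prod_{i\in I}(p_i+1-\varsigma_ia_{p_i}(E))$. Up to a constant and a sign, all remaining factors are unit-valued functions of single primes $p_i$. This proves the formula up to a constant. By Corollary \ref{cor:bsd} that constant is a unit, unless both sides vanish for all matched $d$, in which case there is nothing to prove.
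\end{proof}

\subsection{The alternating structure}\label{sec:alt}

\begin{lemma}\label{lem:q}
For finite commutative $R$-algebras $\mathcal A$, there are quadratic forms
$$q_v:H^1(G_v,\T\otimes\mathcal A)\to\mathcal A,$$
functorial in $\mathcal A$ and depending only on $\chi|_{G_v}$, whose polar forms are the cup products. On global classes, $\sum_vq_v=0$. For $p\notin\Sigma_0$, the form $q_p$ vanishes on unramified classes if $\chi(\tau_p)=1$ in $\mathcal A$.
\end{lemma}

\begin{proof}
In a basis of $T$, let $Q(s)=s_1^2+s_1s_2+s_2^2$, with polar form $Q(s,s')$. Modulo $2$, the polynomial $Q$ is $\mathrm{GL}_2(\F_2)$-invariant, and $Q(s,s')\equiv\langle s,s'\rangle$. So both fractions in
$$b\big((s,\sigma),(s',\sigma')\big)=\chi(\sigma)\frac{\langle s,\rho(\sigma)s'\rangle-Q(s,\rho(\sigma)s')}2+\frac{\det\rho(\sigma)\,Q(s')-Q(\rho(\sigma)s')}2$$
are polynomials over $\Z_2$. Thus $b$ is a $2$-cochain on $(\T\otimes\mathcal A)\rtimes G_\Sigma$ with values in $\mathcal A(1)$.

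Since $\chi^2=1$, the cochain $2b$ is the cup square of the tautological cocycle plus the coboundary of $Q$. The cocycle identity for $b$ therefore holds as an identity of polynomials. Pull $b$ back along $\sigma\mapsto(u(\sigma),\sigma)$, and let $q_v(u)$ be its local invariant. Cohomologous cocycles give conjugate homomorphisms, hence the same value. The polar form of the pullback differs from $u\cup u'$ by the coboundary of an integral cochain $\frac12(Q(u,u')\pm\langle u,u'\rangle)$. The last two assertions follow from global reciprocity and from $H^2(\hat\Z,\cdot)=0$.
\end{proof}

Let $\mathcal A$ be the quotient of $R[x_p:p\in\mathcal P]$ by the $\mathbb A_p$ and all cubic monomials. Apply the lemma to the tautological class.

At silent primes this class is zero. At $v\in\Sigma_2$, it is a specialization of the universal element of $Z_v$. That element is defined over a torsion-free ring, where $2q_v=0$ because the Kummer image is isotropic. So these places contribute nothing.

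For $p\in\mathcal P$, the corresponding local universal class gives a binary quadratic form $q_p(x_p,y_p)$, with coefficients in the subring generated by $\chi(G_p)$. Reciprocity now gives an identity of polynomials over $R$:
\begin{equation}\label{eq:rec}
\sum_{p\in\mathcal P}q_p(x_p,y_p)=\sum_{p,p'\in\mathcal P}\mathbb A_p\,\mathbb H_{pp'}\,x_{p'},\qquad\mathbb H_{pp'}\in R.
\end{equation}
By the last assertion of the lemma, the coefficient of $y_p^2$ in $q_p$ is divisible by $1-\chi(\tau_p)$.

Specialize at a matched $d$, and set $x_p=0$ for $p\nmid d$. These primes then disappear from \eqref{eq:rec}. Write $x_i=x_{p_i}$ and $w=A(d)x$, and express $q_{p_i}$ in the variables $x_i,w_i$. Its coefficients are as follows.
\begin{itemize}
\item The coefficient of $x_i^2$ is zero, since $w_i=0$ defines the Kummer cocycles.
\item The coefficient of $w_i^2$ is even, by the preceding paragraph.
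\item The coefficient of $x_iw_i$ is odd, by local duality modulo $2$.
\end{itemize}
Thus $q_{p_i}=w_i(x_i+2\beta_ix_i+2\gamma_iw_i)$, where $\beta_i,\gamma_i\in\Z_2$ depend only on $p_i$ and $\varsigma_i$. View $\beta,\gamma$ as diagonal matrices, and put $H(d)=(\mathbb H_{p_ip_j}(d))$. For every $d$ in the slice, define
$$P(d)=1+2\big(\beta+\gamma A(d)-H(d)\big),\qquad B(d)=P(d)^{\rm t}A(d).$$
For matched $d$, equation \eqref{eq:rec} says that $x^{\rm t}B(d)x=0$ identically.

\subsection{Proof of Theorem \ref{thm:pf}}
On a cube, $P$ has entries in $\Z_2[\Gamma]$, and
$$\det P\equiv1+2\sum_{i\in J}(\beta_i+\gamma_iA_{ii}-H_{ii})\pmod{4\Z_2[\Gamma]}.$$
The map $R\to\F_2[\Gamma]$ depends only on the cube. So modulo $2$, the $i$th summand depends only on the cube and $p_i$. Hence $\det P$ is tame, and (1) holds with $V=V'/\det P$. Part (2) holds because $B_{ij}=\mathbb L_{p_ip_j}$ in $\F_2[\Gamma]$.

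For (3), note that $\chi(\tau_p)=1$ in $\F_2[\Gamma]$. There also $\epsilon_p=p+1-\chi(\varphi_p)a_p(E)=0$, because $a_p(E)$ is even. So the $p$th basis vector of $\F_2[\Gamma]^{\mathcal P}$ solves all the equations. Let $\xi_p$ represent the resulting class. It is unramified at the other primes of $\mathcal P$, and locally trivial at the silent primes. The two formulas in (3) restate that its coordinates are $x_p=1$ and $y_q=\mathbb L_{qp}$.\qed

\section{Grids of twists}\label{sec:grids}

\subsection{A bilinear estimate}
The following estimate is of a standard type (compare \cite[\S5]{Sm1}). We need it uniformly in the degree.

\begin{lemma}\label{lem:bil}
Let $K$ be a number field of degree $n$, and let $3\le P\le Q$ and $Z\geq3$. Let $\Psi$ be a set of at most $P$ characters $G_K\to\{\pm1\}$. Suppose that each cuts out a field whose ramified rational primes have product at most $Q$. Let $q$ run over a set of primes $\le Z$, unramified in these fields, with $\varphi_q\in G_K$. If $|b_q|\le1$, then
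$$\sum_{\psi\in\Psi}\Big|\sum_qb_q\psi(\varphi_q)\Big|\le PZ\,\Theta^n\exp\Big(-\frac{\log P\log Z}\Theta\Big),\qquad\Theta=Cn^2\log(QZ),$$
with $C$ absolute.
\end{lemma}

\begin{proof}
View the $\psi$ as Hecke characters. Each $q$ determines a prime of $K$ of norm $q$. The fields cut out by the products $\psi\psi'$ have discriminant $Q^{O(n^2)}$ \cite[\S1]{Se}. Mellin inversion and the convexity bound \cite{Ra} give, for $Y\geq3$,
$$\sum_{\mathfrak a}\psi(\mathfrak a)\psi'(\mathfrak a)e^{-N\mathfrak a/Y}\ll Y^{1/2}Q^{O(n^2)}\qquad(\psi\ne\psi').$$
For $\psi=\psi'$, the sum is $\ll Y\zeta_K(1+1/\log Y)\le Y(1+\log Y)^n$.

Take $Y=Z^m$, with $m$ minimal such that $Y\ge Q^{C_1n^2}$, where $C_1$ is a large constant. By duality, the large sieve constant of $\Psi$ on ideals of norm $\le Y$ is $O(Y(1+\log Y)^n)$. Apply this to the $m$th power of the sum over $q$:
$$\sum_\psi\Big|\sum_qb_q\psi(\varphi_q)\Big|^{2m}\ll m!\,Z^{2m}(1+m\log Z)^n.$$
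Since $m\log Z\ll n^2\log(QZ)$, H\"older's inequality finishes the proof.
\end{proof}

\subsection{Regular cells}
Let $X$ be large. Put
$$\LL=\log\log X,\qquad k=\lfloor\LL/25\rfloor,\qquad y=\exp(\LL^4).$$
Cut $(y,\infty)$ into consecutive intervals $(P,P+P/\log X]$. By the prime number theorem, those with $P\le X$ contain $\gg P/\log^2X$ primes. Let $y_1$ be the first endpoint above $\exp(\log^{3/4}X)$, and call primes $>y_1$ \emph{large}.

A \emph{box} $\mathcal B$ is the set of all $d=d_0p_1\cdots p_n$, where $d_0$ is a fixed $y$-smooth integer and the $p_i$ run over $n$ distinct intervals. Put $\Sigma_1=\Sigma_0\cup\{p\mid d_0\}$. Divide $\mathcal B$ into \emph{cells} by fixing, for each $i$, the action of $\varphi_{p_i}$ on $M$ and the square classes of $p_i$ at $\Sigma_1$. The root number is constant on a cell.

A cell is \emph{regular} if it lies in $\DD^+(X)$, if
$$n\le3\LL,\qquad|\Sigma_1|\le\LL/\sqrt{\log\LL},$$
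and if the $p_i$ include at least $k$ large silent primes and at least $k$ large transposition primes. The boxes containing regular cells are disjoint subsets of $[-2X,2X]$, and each has $\exp(O(\LL^2))$ cells.

\begin{lemma}\label{lem:reg}
All but $O(X/\log^\delta X)$ of the $d\in\DD^+(X)$ lie in a regular cell and satisfy
\begin{equation}\label{eq:small}
H^1(G_{\Sigma_1},M)\longrightarrow\prod_{p\mid d,\ y<p\le y_1}H^1(G_p,M)\quad\text{is injective.}
\end{equation}
\end{lemma}

\begin{proof}
For multiplicative $f$ with $0\le f(p^j)\le2$, we use the bound
\begin{equation}\label{eq:HT}
\sum_{m\le Z}f(m)\ll Z\exp\Big(\sum_{p\le Z}\frac{f(p)-1}p\Big)
\end{equation}
of \cite[Theorem 01]{HT}. It shows that $n>3\LL$ for $O(X/\log X)$ values of $d$. Of the other $d$, only $O(X\LL/\log X)$ have two prime factors in one interval, or lie in a box which crosses $\pm X$. The number with at least $j$ prime factors $\le y$ is $\ll X(\sum_{p\le y}1/p)^j/j!$, which disposes of the condition on $\Sigma_1$.

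The sum of $1/p$ over the large silent primes $p\le X$ is $\LL/12+O(1)$. For transposition primes it is greater. Give such primes the weight $1/2$ in \eqref{eq:HT}. Then the number of $d$ with fewer than $k$ of them is $\ll X2^ke^{-\LL/24}\ll X/\log^\delta X$.

Finally, fix $d_0$ with $\Sigma_1$ as above, and a nonzero class $\zeta\in H^1(G_{\Sigma_1},M)$. It cuts out a Galois extension $K_\zeta\supsetneq\Q(M)$ of $\Q$, of degree at most $24$ and discriminant $\exp(O(\LL^5))$. The convexity bound \cite{Ra} gives $\zeta_{K_\zeta}(1+1/\log y_1)\ll\LL^{O(1)}\log y_1$. So the primes in $(y,y_1]$ that split completely in $\Q(M)$ but not in $K_\zeta$ satisfy
$$\sum\frac1p\ge\Big(\frac16-\frac1{12}\Big)\frac{3\LL}4-O(\log\LL).$$
At each of them $\zeta$ is locally nontrivial. By \eqref{eq:HT}, the number of $d$ with smooth part $d_0$ which avoid them all is
$$\ll\frac X{|d_0|\log y}(\log X)^{-1/16+o(1)}.$$
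Now sum over the $(\log X)^{o(1)}$ classes $\zeta$, and use $\sum1/|d_0|\ll\log y$.
\end{proof}

\subsection{$2$-Selmer groups}\label{sec:sel}
In a regular cell, let $J_0$ be the set of indices of the large transposition primes. For $J\subset J_0$, define $\Sel^J$ as $\Sel_2(E^{(d)})$, but with the unramified condition at the primes $p_j$ with $j\in J$. Call a nonempty $J$ \emph{admissible} for $d$ if $\Sel^J=0$ and $\dim\Sel_2(E^{(d)})\in\{0,|J|\}$.

By \eqref{eq:sha} and duality, for $p\notin\Sigma_0$ and $t\in M^{\varphi_p}$ we can fix a cocycle $x_{p,t}$ on $G_{\Sigma_0\cup\{p\}}$ with $x_{p,t}(\tau_p)=t$. Every cocycle unramified outside $\Sigma_1$ and the $p_i$ has the form
\begin{equation}\label{eq:x}
x=\zeta+\sum_ix_{p_i,t_i},\qquad\zeta\in Z^1(G_{\Sigma_1},M).
\end{equation}
Write $\chi_d=(-1)^{[d]}$. By \eqref{eq:tame}, the Kummer condition at $q=p_j$ is
\begin{equation}\label{eq:kum}
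x(\varphi_q)+[d](\varphi_q)\,t_j+\tfrac12(1-\rho(\varphi_q))\tilde t_j=0\quad\text{in }M_j:=M/(\varphi_q-1)M,
\end{equation}
where $\tilde t_j\in T$ lifts $t_j$.

\begin{lemma}\label{lem:adm}
All but $O(X/\log^\delta X)$ of the $d$ in regular cells have an admissible set.
\end{lemma}

\begin{proof}
Fix $a\in J_0$. We first prove that, with the allowed number of exceptions, the following holds.
\begin{itemize}
\item[$(*)$] A class \eqref{eq:x} is zero if $t_j=0$ for all $j\in J_0$ and \eqref{eq:kum} holds for all $j\ne a$.
\end{itemize}
If all $t_i$ vanish, this follows from \eqref{eq:small}. Otherwise fix $\zeta$, the tuple $(t_j)$, and an index $i$ with $t_i\ne0$. We show that the left sides of \eqref{eq:kum}, for $j\neq i,a$, are jointly equidistributed on the cell.

A nontrivial character of $\prod M_j$ is given by Frobenius-fixed vectors $w_j$. Choose $j$ with $w_j\neq0$, and vary only $p=p_i$ and $q=p_j$. Up to factors depending on one of these primes, the character equals $\psi_p(\varphi_q)$, where
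$$\psi_p(\sigma)=(-1)^{\langle w_j,\;x_{p,t_i}(\sigma)+[p](\sigma)t_j\rangle}.$$
This is a character of $G_K$, where $K\subset\Q(M)$ is the field fixed by $\varphi_q$. Its exponent at $\sigma\tau_p\sigma^{-1}$ is $\langle w_j,\sigma t_i+t_j\rangle$, which is nonzero for some $\sigma$. So $\psi_p$ ramifies above $p$, and the $\psi_p$ are distinct. Lemma \ref{lem:bil}, with $Q\ll P$, bounds the character sum by $|\mathcal B|\exp(-\LL^3)$.

Now sum over $\zeta$ and over the $\prod_{j\notin J_0}|M_j|$ tuples. The failures form a proportion at most $2^{O(|\Sigma_1|)-|J_0|}\ll\log^{-\delta}X$ of the cell, plus an error $|\mathcal B|\exp(O(\LL)-\LL^3)$. Summing over cells proves $(*)$.

Assume $(*)$, and suppose first that $\Sel_2\neq0$. The residues at $J_0$ are injective on $\Sel_2$, so we can choose $J$ such that they give an isomorphism $\Sel_2\cong\F_2^J$. Pairing a class in $\Sel^J$ with $\Sel_2$ shows that it is locally trivial at $J$. So it lies in $\Sel_2$ and has zero residues at $J$. It therefore vanishes.

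Suppose next that $\Sel_2=0$. By duality, relaxing the conditions at $J\subset J_0$ gives a group of dimension $|J|$. Let $x_j$ generate the group relaxed at $j$ alone. Reciprocity shows that $x_a$ ramifies at $p_b$ if and only if $x_b$ ramifies at $p_a$. If $x_a$ ramifies at $p_a$, take $J=\{a\}$. Otherwise $(*)$ shows that it ramifies at some $p_b$ with $b\in J_0$, and we take $J=\{a,b\}$. In either case the residue matrix of the $x_j$, $j\in J$, is invertible. So $\Sel^J=0$.
\end{proof}

\subsection{Classes}
Divide each regular cell into \emph{classes} by fixing, for all $i$, $j$ and $t$:
\begin{itemize}
\item the local cohomology classes of $x_{p_i,t}$ at $\Sigma_1$;
\item the values at $\varphi_{p_j}$ of $x_{p_i,t}$, $\chi_{p_i}$, $\chi_{d_0}$, $\rho\bmod4$, and a basis of $Z^1(G_{\Sigma_1},M)$.
\end{itemize}
Each condition involves at most two primes, and a box has $\exp(O(\LL^2))$ classes. By \eqref{eq:kum}, admissibility is constant on a class.

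For each class that has an admissible set, choose one such set $J$, and also a set $I$ of $k$ large silent indices. Fix the primes outside $I\sqcup J$, and let $Y$ be the resulting subset of the class. If we impose only the conditions involving a single varying prime, we obtain a slice containing $Y$. For suitable signs $\varsigma_i$, every element of $Y$ is matched.

Let $\mathcal B_Y$ be the set of elements of the box with the same fixed primes. We have shown that the nonempty sets $Y$ partition $\DD^+(X)$ up to $O(X/\log^\delta X)$ exceptions, and that
\begin{equation}\label{eq:total}
\sum_Y|\mathcal B_Y|\le X\exp(O(\LL^2)).
\end{equation}

\section{Equidistribution of central values}\label{sec:proof}

\subsection{Weyl differencing}
Fix $Y$, and take $V$ and $B$ from Theorem \ref{thm:pf}. Write $e(x)=e^{2\pi ix}$.

\begin{lemma}\label{lem:weyl}
Let $1\le h\le k$. Let $l$ and $\Xi_{ij}$ ($i<j$ in $J$) be integers, with some $\Xi_{ab}$ odd. Then
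$$\Big|\sum_{d\in Y}e\Big(\frac{\sum_{i<j}\Xi_{ij}B_{ij}(d)}{2^{h+1}}+\frac{l\,V(d)}{2^{h+2}}\Big)\Big|\le|\mathcal B_Y|\exp(-\log^{2/5}X).$$
\end{lemma}

\begin{proof}
Vary only $p_a$, $p_b$ and $h$ primes indexed by $I$. The indicator function of $Y$ is a product of functions of two primes. Take absolute values for each $(p_a,p_b)$, and discard the factor involving both of them. Apply the Cauchy--Schwarz inequality in each of the $h$ silent variables. This bounds the $2^h$th power of the mean by an average, over cubes and over $(p_a,p_b)$, of the alternating product of the summand over the vertices. Degenerate cubes, with some $p_i=p_i'$, contribute $O(y_1^{-1/2})$.

Fix a nondegenerate cube. The indicator factors become separate conditions on $p_a$ and on $p_b$. They force both primes to split in $K_\Gamma$, because the class fixes the quadratic symbols. The phase becomes
$$(-1)^{\sum_{i<j}\Xi_{ij}\tp(B_{ij})}\;e\big(l\tp(V)/4\big).$$
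Since $V$ is tame, the last factor is a function of $p_a$ times a function of $p_b$. By Theorem \ref{thm:pf}(2), the same holds for each term with $(i,j)\neq(a,b)$. By Theorem \ref{thm:pf}(3), the remaining term is $\psi_{p_b}(\varphi_{p_a})$, where
$$\psi_p(\sigma)=(-1)^{\tp\langle m_a,\xi_p(\sigma)\rangle}.$$
This is a character of $G_K$, where $K$ is the compositum of $K_\Gamma$ and the cubic field $\Q(m_a)$.

The fields $K_\Gamma$ and $\Q(M)$ are linearly disjoint. So some $\sigma$ maps to $(-1,\dots,-1)\in\Gamma$ and has $\langle m_a,\sigma m_b\rangle=1$. Then $\psi_p(\sigma\tau_p\sigma^{-1})=-1$. Thus $\psi_p$ ramifies above $p$ and above no other prime of $X_b$, and the $\psi_p$ are distinct.

Apply Lemma \ref{lem:bil} with $n=3\cdot2^h\le3\log^{0.028}X$, with $Q=X^3$, and with $P,Z\geq y_1$. The mean over $(p_a,p_b)$ is $O(\exp(-\log^{0.44}X))$. Taking the $2^h$th root proves the lemma.
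\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Put $j=\lfloor k/2\rfloor$, so that $2^{-j}\ll\log^{-\delta}X$. Each Fourier expansion below has $\exp(O(\LL^3))$ terms. By Lemma \ref{lem:weyl} and \eqref{eq:total}, the errors are negligible even after summing over all $Y$. Write $\ker B$ for the kernel on $(\Q_2/\Z_2)^J$.

\emph{Step 1: Selmer groups of large exponent.} We claim that $2^j$ kills $\Sel_{2^\infty}(E^{(d)})$ for all but $O(X/\log^\delta X)$ of the $d\in\DD^+(X)$. There is nothing to prove if $\Sel_2=0$ on $Y$. Otherwise $r=|J|$ equals $\dim\Sel_2$, which is even by the $2$-parity theorem \cite{Mo}, and $B\equiv0\pmod2$ on $Y$. By Lemma \ref{lem:weyl} with $l=0$, the matrix $B/2$ is equidistributed among the alternating matrices modulo $2^j$.

A uniformly random alternating matrix modulo $2^j$ kills a given primitive vector with probability $2^{-j(r-1)}$. So on average it kills at most $2^j$ primitive vectors. If it kills one, it kills at least $\frac34\cdot4^j$, because $r$ is even. Hence it kills one with probability $O(2^{-j})$. This proves the claim. With Corollary \ref{cor:bsd}, it proves part (1) for $m=0$.

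\emph{Step 2: the odd part.} Let $\lambda$ be an even Dirichlet character of conductor $2^c$, with $4\le c\le j$. Let $0\le f\le j$, and put $h=f+c-2\le k$. For alternating $B$, define
$$\Phi(B)=\lambda\big((\det B)^{\rm odd}\big)$$
if $\ker B$ belongs to $\mathcal G$ and has exponent $2^f$, and $\Phi(B)=0$ otherwise.

Suppose $\Phi(B)\ne0$. Then $B^*=2^fB^{-1}$ is an integral alternating matrix, nonzero modulo $2$. For alternating $Z$,
$$B+2^hZ=B(1+2^{c-2}B^*Z),\qquad\det(1+2^{c-2}B^*Z)\equiv1+2^{c-1}\sum_{a<b}B^*_{ab}Z_{ab}\pmod{2^c}.$$
Therefore
$$\Phi(B+2^hZ)=(-1)^{\sum_{a<b}B^*_{ab}Z_{ab}}\,\Phi(B).$$
So $\Phi$ has period $2^{h+1}$, and has mean zero on every residue class modulo $2^h$. Its Fourier expansion thus contains only frequencies $\Xi$ with an odd entry. Also $\lambda(V)$ depends only on $V$ modulo $2^{h+2}$. By Lemma \ref{lem:weyl}, the sum of $\Phi(B(d))\lambda(V(d))$ over $Y$ is negligible.

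By Theorem \ref{thm:pf}(1), the nonzero terms of this sum equal $\lambda(S(d)^{\rm odd})$. Let $\DD'$ consist of the $d\in\DD_{\mathcal G}(X)$ which lie in some $Y$ and whose Selmer group is killed by $2^j$. Summing over $f$ and $Y$, we obtain
$$\sum_{d\in\DD'}\lambda\big(S(d)^{\rm odd}\big)\ll X\exp(-\log^{1/3}X).$$

\emph{Step 3: conclusion.} For $3\le c\le j$, detect the congruence $S(d)^{\rm odd}\equiv\pm a\pmod{2^c}$ with the $2^{c-2}$ even characters. Only two of them have conductor less than $16$. So, up to a negligible error, the congruence has at most $2^{3-c}|\DD'|$ solutions in $\DD'$. Taking $c=j$, and all groups for $\mathcal G$, proves part (1) for $m\ne0$.

Since $S(d)^{\rm odd}$ is a square, it is $1$ modulo $8$. So for $a\equiv1\pmod8$ the sign is determined, and the two characters contribute exactly $2^{3-c}|\DD'|$. This proves part (2) for $c\le j$. For $c>j$, both the count and the main term are $O(X/\log^\delta X)$, by the case $c=j$.\qed

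\subsection{Proof of Corollary \ref{cor:main}}
By part (2) with large $c$, each value of $S(d)^{\rm odd}$ occurs $O(X/\log^\delta X)$ times. There are at most $H^{1/2}$ odd squares up to $H$. The twists with $S(d)=0$ are bounded by part (1).\qed

\section{Examples}\label{sec:ex}

\begin{example}
The two curves worked out in \cite{KL} are
$$11a1:\ y^2+y=x^3-x^2-10x-20,\qquad37a1:\ y^2+y=x^3-x.$$
Both have mod $2$ image $S_3$. One may take $d_*=1,-3$ for the first and $d_*=5,-7$ for the second. These four twists have conductor below $5000$, so \eqref{eq:base} is covered by Miller's verification \cite{Mil}. For these two curves, Theorem \ref{thm:main}(1) is therefore independent of \cite{OA1,OA2}.
\end{example}

\begin{example}
Take $\mathcal G=\{0\}$ and $c=4$. By \cite[Theorem 1.5]{Sm1}, a positive proportion of the twists of $E$ have trivial $2$-Selmer group. Theorem \ref{thm:main} shows that asymptotically half of them have $|\Sha|\equiv1\pmod{16}$, and half have $|\Sha|\equiv9\pmod{16}$. Those with trivial $\Sha$ have density zero.
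\end{example}

\end{document}
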